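\documentclass[12pt,english,a4paper]{smfart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{smfthm}
\usepackage[headings]{fullpage}
\usepackage{amssymb, hyperref}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Av}{\mathbf{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\eps}{\varepsilon}
\newcommand{\jump}{\mathsf{J}}
\newcommand{\defini}{\textbf}

\NumberTheoremsIn{section}

\title{Sieved lattices and the moat problem in number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Join two integers of a number field when their coordinates in a fixed integral basis differ by at most $D$. We prove that a connected set of primes then has at most $\exp\exp(D^C)$ elements, where $C$ does not depend on $D$. Thus, in every number field, it is impossible to walk to infinity on the primes with bounded steps. This was known for $\Q$ and, recently and without an explicit bound, for $\Q(i)$. We also prove that every connected set of $n$ algebraic integers contains an element with at least a constant times $\log\log\log n$ prime ideal factors, for fixed $D$ and large $n$. Both results come from a theorem on the colourings of $\Z^d$ produced by sieving out cosets of prime index. Unlike the coprime colouring, these have bounded white clusters in every Cayley graph.
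\end{abstract}

\begin{document}

\maketitle

\section{Introduction}

Fix $d\ge1$. Suppose that, for each prime $p$ in some set, we are given a coset $B_p$ of a subgroup of $\Z^d$ containing $p\Z^d$. Call a point of $\Z^d$ \defini{black} if it lies in some $B_p$ and \defini{white} otherwise. Once $\Z^d$ has been turned into a graph, can one travel to infinity through white points?

When the subgroups are the $p\Z^d$ themselves, we get the coprime colouring. For $d\ge2$ and independent uniform cosets, it almost surely has an infinite white cluster in the usual graph structure \cite{vardi99, martineau, llm}. Le Fourn, Liu and Martineau \cite{llm} prove this by exhibiting long white lines. Such lines are available because a line meets only a proportion $p^{1-d}$ of the cosets of $p\Z^d$.

This paper is about subgroups of index $p$, for which a line typically meets every coset. One then expects white clusters to be finite, whatever the cosets and whatever the Cayley graph. For $d=1$, this follows from the Chinese Remainder Theorem. For $d\ge2$, a path may bend around the black points, and the question becomes much harder.

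\begin{enonce*}[remark]{Convention}
The letter $p$ always denotes a prime number, $\|\cdot\|$ is the supremum norm, and $D\ge2$ is an integer. A subset of $\Z^d$ is \defini{$D$-connected} if it is connected in the graph where $x$ and $y$ are adjacent when $0<\|x-y\|\le D$. Every Cayley graph of $\Z^d$ is a subgraph of one of these graphs.
\end{enonce*}

The main examples come from number fields. Let $K$ be a number field of degree $d$, and identify its ring of integers $\OK$ with $\Z^d$ by choosing a basis. A prime ideal of norm $p$ is a subgroup of index $p$, and sieving by these ideals leads to the following problem.

\begin{enonce}{Problem}
\label{problem}
Can the prime elements of $\OK$ contain an infinite $D$-connected set?
\end{enonce}

For $K=\Q(i)$, this is the Gaussian moat problem, raised by Gordon in 1962. It was recently answered in the negative by OpenAI \cite{openai}, through a planar argument which gives no explicit bound on the size of clusters. We solve Problem~\ref{problem} for all number fields, with a bound. In the next three statements, constants depend only on $K$ and on the chosen basis.

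\begin{theo}[Moats in number fields]
\label{thm:moat}
There is a constant $C$ such that, for every $D$, every $D$-connected set of irreducible elements of $\OK$ has at most $\exp\exp(D^C)$ elements. In particular, this holds for prime elements.
\end{theo}

In other words, any long sequence of $n$ distinct primes of $\OK$ makes a step of length at least $(\log\log n)^c$, for some constant $c>0$. This is new for the Gaussian primes as well. For $K=\Q(\sqrt2)$, Theorem~\ref{thm:moat} proves a conjecture of Li, Miller, Popescu, Sarnecki and Wattanawanichkul \cite{lmpsw}.

Allowing a bounded number of prime factors does not help the walker. Write $\omega(x)$ for the number of distinct prime ideals containing $x$, so that $\omega(0)=\infty$.

\begin{theo}[Prime factors along connected sets]
\label{thm:omega}
There are $c,C>0$ such that, for every $D$ and every $n\ge16$, every $D$-connected subset of $\OK$ with at least $n$ elements contains some $x$ satisfying
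\[
\omega(x)\ge c\log\log\log n-C\log D.
\]
\end{theo}

The obstruction is periodic, and it does not depend on which cosets are removed.

\begin{theo}[Finitely many primes suffice]
\label{thm:periodic}
There is a constant $C$ such that the following holds for every $D$. For each prime ideal of $\OK$ of norm at most $\exp(D^C)$, choose any one of its cosets and colour it black. Then every $D$-connected white set has at most $\exp\exp(2D^C)$ elements.
\end{theo}

The ring structure plays almost no role in the proofs. Let $A\ge1$. An \defini{$A$-linear sieve} on $\Z^d$ is given by a set $\PP$ of primes and, for each $p\in\PP$, a surjective homomorphism $\phi_p:\Z^d\to\F_p$ and a coset $B_p=\phi_p^{-1}(\beta_p)$, such that
\begin{equation}
\label{eq:H}
\prod_{p\in\PP\,:\,\phi_p(v)=0}p\ \le\ (2\|v\|)^A\qquad\text{for every }v\in\Z^d\setminus\{0\}.
\end{equation}
This condition says that a short vector does not lie in many of the kernels. We write $N_P(x)$ for the number of $p\in\PP$ such that $p\le P$ and $x\in B_p$. Here is our main result.

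\begin{theo}[Linear sieves]
\label{thm:sieve}
There are $c,C>0$, depending only on $d$ and $A$, with the following property. Consider an $A$-linear sieve on $\Z^d$ and integers $D\ge2$ and $P\ge3$. Every $D$-connected set with at least $\exp(P^2)$ elements contains some $x$ satisfying
\begin{equation}
\label{eq:main}
N_P(x)\ \ge\ c\sum_{\substack{p\in\PP\\ \log P<p\le P}}\frac1p\ -\ C\log D.
\end{equation}
\end{theo}

The average of $N_P$ over $\Z^d$ is $\sum_{p\in\PP,\,p\le P}1/p$. So when $\PP$ has positive density and $P$ is large, every large connected set contains a point where $N_P$ is at least a fixed fraction of its average. Here is one more consequence.

\begin{theo}[Binary forms]
\label{thm:forms}
Let $F\in\Z[X,Y]$ be homogeneous, irreducible over $\Q$, and of degree at least $2$. There are $c,C>0$ such that, for every $D$ and every $n\ge16$, every $D$-connected subset of $\Z^2$ with at least $n$ elements contains a point where $F$ is divisible by at least $c\log\log\log n-C\log D$ distinct primes.
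\end{theo}

For instance, the visible points of $\Z^2$ percolate with unit steps, whereas those at which $x^3+2y^3$ has at most a thousand prime factors percolate in no Cayley graph.

\vspace{0.25cm}

Section~\ref{sec:context} discusses earlier work and the scope of our results, and the proofs do not depend on it. Section~\ref{sec:reduction} reduces Theorem~\ref{thm:sieve} to an estimate on the probability that a piece of path hits a given residue class. Section~\ref{sec:uniform} proves an equidistribution result valid for arbitrary paths, from which Section~\ref{sec:hitting} derives the estimate. The arithmetic statements are deduced in Section~\ref{sec:applications}.

\section{Motivations and context}
\label{sec:context}

\subsection{Where does the problem come from?}
Gethner and Stark \cite{gethnerstark} recount the origin of the Gaussian moat problem. They proposed to solve it by sieving with finitely many small primes, and did so for steps of Euclidean length at most 2. Tsuchimura \cite{tsuchimura} showed by computation that steps of length 6 do not lead from the origin to infinity. Vardi \cite{vardi98} recast the problem in the language of percolation. He then turned to coprime pairs \cite{vardi99}, a deterministic model in which rigorous results were within reach. The random coprime colouring studied in \cite{martineau, llm} is the local limit of that model.

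Problem~\ref{problem} has been investigated in imaginary quadratic fields by Prasad \cite{prasad}. In $\Z[\sqrt2]$, it is shown in \cite{lmpsw} that there is no infinite walk staying within bounded distance of an asymptote of the norm form. As far as we know, $\Q$ and $\Q(i)$ were the only fields for which the problem had been solved.

\subsection{What is borrowed, and what is new?}
The architecture of our proof comes from \cite{openai}. There, the path is deterministic and one samples a random time through a sequence of jumps of decreasing range. Each jump increases the entropy of the residues of the current position. This is converted into a coverage statement, by sharing the entropy of one piece of data among many primes. Finally, the next steps of the path are used to refute candidate residues, and the resulting information is bounded by a version of Tao's entropy decrement argument \cite{tao16}. We follow all these ideas, although we invoke no statement of \cite{openai}.

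The entropy gain of \cite{openai} rests on two planar facts. The differences of a piece of path fill an area, and determinants show that random products of conjugate primes separate these differences. This may well adapt to other quadratic fields. In higher dimension, however, the differences of a curve need not fill a volume. Sums of $d$ points of the curve do, but only if these points are chosen in a dependent way, and the usual entropy inequalities for sums require independence.

The main new step is Lemma~\ref{lem:coupled}, which passes from dependent to independent sums. It leads to an entropy gain in every dimension under the sole assumption \eqref{eq:H}. The resulting equidistribution concerns only a vanishing proportion of the primes at a time. To compensate, we test residues modulo $p$ with pieces of path of length close to $p$, which may visit the same residue repeatedly. Handling these repetitions is the second new step, in Section~\ref{sec:hitting}.

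Three other ingredients have precedents. Lemma~\ref{lem:geometry} is a discrete form of the fact that sums of continua have interior points \cite{bjj}, and its degree argument extends the planar one of \cite{openai}. Conditioning on a few random coordinates to obtain near-independence is known as pinning \cite{montanari}. Our use of \eqref{eq:H} is that of Gallagher's larger sieve \cite{gallagher}.

\subsection{What are the limits of these results?}
Condition \eqref{eq:H} cannot be dropped: if $B_p=p\Z\times\Z$ for every $p$, the line $\{1\}\times\Z$ is white. Neither can linearity. For every odd $p$, there are $y$ and $z$ such that $-y^2-z^2$ is not a square modulo $p$. By the Chinese Remainder Theorem, for every $P$, there is thus a line $2\Z\times\{y\}\times\{z\}$ on which $x^2+y^2+z^2$ has no prime factor up to $P$.

Theorem~\ref{thm:sieve} bounds the white clusters for every $D$ as soon as the sum in \eqref{eq:main} is unbounded in $P$. We do not know whether the mere divergence of $\sum_{p\in\PP}1/p$ is enough. Also, the double exponential in Theorem~\ref{thm:moat} is probably not optimal: the model of \cite{vardi98} suggests that the Gaussian cluster near the origin has size exponential in $D^2$.

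\section{Reduction to a hitting estimate}
\label{sec:reduction}

In this section, we prove Theorem~\ref{thm:sieve} assuming Claim~\ref{claim:hit} below. Until the end of Section~\ref{sec:hitting}, we fix an $A$-linear sieve on $\Z^d$ and an integer $D\ge2$. Constants, including those implied by $\mathcal O(\cdot)$, depend only on $d$ and $A$. For $x\in\Z^d$, we write $x_p:=\phi_p(x)$. If $J$ is a finite set or tuple of elements of $\PP$, we write $x_J:=(x_p)_{p\in J}$.

\subsection{From connected sets to paths}
A \defini{path} is an injective map $\gamma:\N\to\Z^d$ such that $\|\gamma(t+1)-\gamma(t)\|\le D$ for all $t$. It suffices to prove the following statement.

\begin{prop}
\label{prop:path}
There are $c,C>0$ such that, for every path $\gamma$ and every integer $P\ge3$, some point $x=\gamma(t)$ with $t<\exp(P^2)$ satisfies \eqref{eq:main}.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}, assuming Proposition~\ref{prop:path}]
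Passing to a connected subset, we may assume that our set is finite. The vertices of a finite connected graph can be listed, with any prescribed last vertex, so that consecutive ones are at graph distance at most 3 \cite{sekanina, karaganis}. End the list at a point with maximal first coordinate, and continue forever by steps $(1,0,\dots,0)$. Proposition~\ref{prop:path} applies to this sequence, with $3D$ in place of $D$.
\end{proof}

From now on, the path $\gamma$ is fixed and all randomness lies in the choice of times. A \defini{jump of range $\ell$} is a Markov kernel on $\N$ sending each $t$ to a random element of $[t,t+\ell]$. The \defini{word} of length $L$ at time $t$ is
\[
w_L(t):=\bigl(\gamma(t+i+1)-\gamma(t+i)\bigr)_{0\le i<L}.
\]
Informally, if the path avoids $B_p$, then a word of length $L$ should rule out a proportion about $L/p$ of the values of $\gamma(t)_p$. Each prime should therefore cost about $1/p$ units of information per step. But a step carries only $\mathcal O(\log D)$ units.

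\subsection{Some facts about entropy}
All our random variables take finitely many values. We write $H$ for Shannon entropy and $I$ for mutual information, with natural logarithms, and refer to \cite{coverthomas} for their basic properties. If $V$ takes values in a finite abelian group $G$, its \defini{deficit} given $Z$ is
\[
\delta(V\mid Z):=\log|G|-H(V\mid Z).
\]
We have $\delta(V)\le\delta(V\mid Z)\le\delta(V)+H(Z)$. The deficit of a tuple is at least the sum of the deficits of its entries. We shall also use the following facts.

\begin{enumerate}
\item[(E1)] \emph{Pinsker's inequality.} Replacing $V$ by an independent uniform element of $G$ changes the law of $(V,Z)$ by at most $\sqrt{\delta(V\mid Z)}$ in total variation. Resampling $V$ from its conditional law given $Z$ changes the law of $(V,U,Z)$ by at most $\sqrt{I(V;U\mid Z)}$.

\item[(E2)] \emph{Continuity.} If the laws of $(V,Z)$ and $(V',Z')$ are within $\tau$ in total variation, and if $V$ and $V'$ take at most $a$ values, then
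\[
|H(V\mid Z)-H(V'\mid Z')|\le2\sqrt\tau+\tau\log a.
\]
To see this, couple the two pairs optimally and condition on whether they agree. The indicator of this event has entropy at most $2\sqrt\tau$.

\item[(E3)] \emph{The Kaimanovich--Vershik inequality} \cite{kv, tao10}. For independent elements $V$, $U$ and $U'$ of an abelian group,
\[
H(V+U+U')-H(V+U)\le H(V+U')-H(V).
\]

\item[(E4)] If $Y^1,\dots,Y^n$ are i.i.d.\ conditionally on $(V,Z)$, then
\[
I(Y^1,\dots,Y^n;V\mid Z)\le n\,I(Y^1;V\mid Z).
\]
Indeed, $H(Y^1,\dots,Y^n\mid Z)\le nH(Y^1\mid Z)$, and equality holds once $V$ is added to the conditioning.

\item[(E5)] If $t$ and $t'$ are random times with $|t'-t|\le\ell$, then $H(\gamma(t')-\gamma(t))\le d\log(2D\ell+1)$.
\end{enumerate}

\subsection{Windows and the hitting estimate}
Set $\eps:=1/(100A)$. For a finite set $W$ of primes, let $\Sigma(W):=\sum_{p\in W}1/p$. A \defini{window at scale $T$} is a set
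\[
W\subset\PP\cap(T,T^{1+\eps}]\qquad\text{such that}\qquad\Sigma(W)\ge T^{-\eps}.
\]
We only consider scales $T$ that are at least $D$ and larger than a suitable constant. The notation $o(1)$ stands for a quantity bounded by a function of $(T,d,A)$ that tends to 0 as $T\to\infty$.

Given a window $W$, a \defini{random prime} is an element of $W$ equal to $p$ with probability $1/(p\,\Sigma(W))$. This probability is at most $T^{-1+\eps}$. Random primes are independent of all random times. Entropies are always computed with the primes held fixed, and $\Av$ denotes the subsequent average over the primes. By \eqref{eq:H}, for every $v\neq0$,
\begin{equation}
\label{eq:kernel}
\Av\,\mathbf 1_{v_p=0}\ \le\ A\,T^{-1+\eps}\,\frac{\log(2\|v\|)}{\log T}.
\end{equation}

\begin{enonce}{Claim}
\label{claim:hit}
Let $W$ be a window at scale $T$, and let $L$ be the largest power of $2$ not exceeding $T^{1-2\eps}$. There is a jump $\jump$ of range $\exp(T^{1-4\eps})$ with the following property.

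Let $\jump'$ be any jump of range $\exp(T^\eps)$ and let $t\in\N$. Let $t^*$ be obtained from $t$ by applying $\jump$ and then $\jump'$. For $p\in W$ and $e\in\F_p$, set
\[
\rho_{t,p}(e):=\Prob\bigl(\gamma(t^*+i)_p=e\text{ for some }0\le i<L\bigr).
\]
Call $p$ \defini{bad for $t$} if at least $T^{20\eps}$ residues $e$ satisfy $\rho_{t,p}(e)<L/(32p)$. Then a random prime is bad for $t$ with probability $o(1)$.
\end{enonce}

This claim does not involve the cosets $B_p$. The extra jump $\jump'$ leaves room for the windows at smaller scales.

\subsection{The cost of one window}
We now show that the path either meets the cosets of a window often, or reveals information about its position.

\begin{lemm}
\label{lem:cost}
Let $W$, $L$, $\jump$ and $\jump'$ be as in Claim~\ref{claim:hit}, and let $Q\subset\PP\cap[1,T^{\eps/2}]$. Let $t$ be the sum of an arbitrary random time and an independent uniform element of $\{0,\dots,\ell-1\}$, where $\ell=\lceil4^{T^{1+\eps}}\rceil$. Let $t^*$ be obtained from $t$ by applying $\jump$ and then $\jump'$. Set $X^*:=\gamma(t^*)$ and
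\[
q_p:=\Prob\bigl(\gamma(t^*+i)\in B_p\text{ for some }0\le i<L\bigr).
\]
Then
\[
\frac{\Sigma(W)}{2A}\ \le\ \frac{513}{L}\,I\bigl(w_L(t^*);X^*_W\mid X^*_Q\bigr)+\frac{128}{L}\sum_{p\in W}q_p.
\]
\end{lemm}

\begin{proof}
Let $X:=\gamma(t)$, $U:=X^*-X$, $w:=w_L(t^*)$ and $Y:=(U,w)$. For $p\in W$, let $Z_p$ be the tuple of all $X_{p'}$ with $p'\in Q$, or with $p'\in W$ and $p'<p$.

\smallskip
\emph{Step 1: the residues of $X$ have large entropy.} Fix $y$ and let $N$ be the product of the $p\in W$ with $p\le y$. Chebyshev's bound $\prod_{p\le z}p\le4^z$ gives $N\le\ell$. If two distinct times $s$ and $s'$ give the same residues for all these primes, then \eqref{eq:H} yields $|s-s'|\ge N^{1/A}/(2D)$. Hence each value of $X_{W\cap[1,y]}$ has probability at most
\[
\ell^{-1}+2DN^{-1/A}\le3DN^{-1/A}.
\]
Thus $H(X_{W\cap[1,y]})\ge\frac1A\log N-\log(3D)$. As $H(X_Q)\le2T^{\eps/2}$ and $D\le T$, the chain rule gives, for every $y$,
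\[
\sum_{p\in W,\ p\le y}\Bigl(H(X_p\mid Z_p)-\tfrac1A\log p\Bigr)\ge-T^\eps.
\]
The weights $1/(p\log p)$ are decreasing and at most $1/T$. By summation by parts,
\begin{equation}
\label{eq:lower}
\sum_{p\in W}\frac{H(X_p\mid Z_p)}{p\log p}\ \ge\ \frac{\Sigma(W)}{A}-T^{\eps-1}=\Bigl(\frac1A-o(1)\Bigr)\Sigma(W).
\end{equation}

\smallskip
\emph{Step 2: many copies of $Y$ nearly determine $X_p$.} Fix $p\in W$. The variable $Y$ determines $\gamma(t^*+i)-X$ for $0\le i<L$. It therefore determines the set of refuted residues
\[
\mathcal R(Y):=\bigl\{a\in\F_p\,:\,a+(\gamma(t^*+i)-X)_p=\beta_p\text{ for some }0\le i<L\bigr\}.
\]
We have $\Prob(X_p\in\mathcal R(Y))=q_p$ and $\Prob(a\in\mathcal R(Y)\mid t)=\rho_{t,p}(\beta_p-a+X_p)$.

Set $\rho:=L/(64p)$ and $n:=\lceil8\rho^{-1}\log p\rceil$, so that $n\le513\,p\log p/L$. Conditionally on $(X_p,Z_p)$, draw $Y^1,\dots,Y^n$ independently from the conditional law of $Y$. Let $\mathcal L$ be the set of residues that belong to at most $n\rho/2$ of the sets $\mathcal R(Y^j)$. By Markov's inequality,
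\[
\Prob(X_p\notin\mathcal L)\le2q_p/\rho=128\,p\,q_p/L.
\]

Let $\eta_p$ be the probability that $p$ is bad for $t$. Call a value of $(X_p,Z_p)$ \emph{typical} if, given this value, $p$ is bad for $t$ with probability at most $1/4$. Atypical values have total probability at most $4\eta_p$.

Condition on a typical value, and recall that $(X_p,Z_p)$ is a function of $t$. When $p$ is not bad for $t$, let $E_t$ be the set of all $a$ such that $\Prob(a\in\mathcal R(Y)\mid t)<2\rho$. It has fewer than $T^{20\eps}$ elements. When $p$ is bad for $t$, let $E_t$ be empty. At most $4T^{20\eps}$ residues belong to $E_t$ with conditional probability at least $1/4$. For any other residue $a$, with conditional probability at least $1/2$, the prime $p$ is not bad and $a\notin E_t$. Such an $a$ therefore belongs to $\mathcal R(Y)$ with conditional probability at least $\rho$. By Chernoff's bound, it belongs to $\mathcal L$ with conditional probability at most $e^{-n\rho/8}\le1/p$. So the conditional expectation of $|\mathcal L|$ is at most $4T^{20\eps}+1$.

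By revealing whether $X_p$ belongs to $\mathcal L$ and using Jensen's inequality, we get
\begin{align*}
H(X_p\mid Y^1,\dots,Y^n,Z_p)&\le\log2+\Prob(X_p\notin\mathcal L)\log p+\E\log(1+|\mathcal L|)\\
&\le\bigl(128\,p\,q_p/L+20\eps+8\eta_p+o(1)\bigr)\log p.
\end{align*}
Together with (E4), this gives
\begin{equation}
\label{eq:upper}
\frac{H(X_p\mid Z_p)}{p\log p}\ \le\ \frac{513}{L}\,I(Y;X_p\mid Z_p)+\frac{128\,q_p}{L}+\frac{20\eps+8\eta_p+o(1)}{p}.
\end{equation}

\smallskip
\emph{Step 3: summing over the window.} We have $20\eps=1/(5A)$, and $\sum_{p\in W}\eta_p/p=o(\Sigma(W))$ by Claim~\ref{claim:hit}. Given $U$, the residues of $X$ and those of $X^*$ determine each other. Hence
\begin{align*}
\sum_{p\in W}I(Y;X_p\mid Z_p)=I(Y;X_W\mid X_Q)&\le H(U)+I(w;X^*_W\mid X^*_Q,U)\\
&\le2H(U)+I(w;X^*_W\mid X^*_Q).
\end{align*}
By (E5), we have $H(U)=\mathcal O(T^{1-4\eps})$, which is $o(L\,\Sigma(W))$. It remains to sum \eqref{eq:upper} over $W$ and compare with \eqref{eq:lower}.
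\end{proof}

\subsection{Adding up the windows}

\begin{proof}[Proof of Proposition~\ref{prop:path}, assuming Claim~\ref{claim:hit}]
Let $\Sigma$ be the sum appearing in \eqref{eq:main}. Let $C_0\ge20$ be a large constant and set $T_0:=\max\bigl(D,(C_0\log P)^{1/\eps}\bigr)$. By Mertens' theorem, the primes of $(\log P,T_0]$ contribute $\mathcal O(\log D)$ to $\Sigma$.

Cut $\PP\cap(T_0,P]$ at the points $T_0^{(1+\eps)^i}$, $i\in\N$. The pieces that are not windows contribute at most $\sum_iT_0^{-\eps(1+\eps)^i}=\mathcal O(1)$, and we discard them. Fix an integer $r$ such that $(1+\eps)^{r-1}\ge2/\eps$. Keep only the windows whose index $i$ lies in the class modulo $r$ contributing the most. We obtain windows $W_1,\dots,W_m$ at scales $T_1<\dots<T_m<P$ such that
\begin{equation}
\label{eq:windows}
T_j^{1+\eps}\le T_{j+1}^{\eps/2}\qquad\text{and}\qquad\sum_{j=1}^m\Sigma(W_j)\ge\frac{\Sigma}{r}-\mathcal O(\log D).
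\end{equation}
If $m=0$, the right-hand side of \eqref{eq:main} is negative for a suitable $C$. We thus assume that $m\ge1$, so that $P>T_0$ is large. Let $L_j$ and $\jump_j$ be given by Claim~\ref{claim:hit} for $W_j$, and set $Q_j:=W_1\cup\dots\cup W_j$ and $Q_0:=\varnothing$.

We define a single random time $t^*$. Start at time 0. For $j=m,m-1,\dots,1$, add a uniform element of $\{0,\dots,\lceil4^{T_j^{1+\eps}}\rceil-1\}$ and then apply $\jump_j$. At the very end, add a uniform element of $\{0,\dots,P^{10}-1\}$.

The moves attached to $W_1,\dots,W_j$ have total range at most $\exp(2T_j^{1+\eps})$. In particular, $t^*<\exp(P^2)$. Moreover, all that follows $\jump_j$ is a jump of range at most
\[
\exp(2T_j^{\eps/2})+P^{10}\le\exp(T_j^\eps).
\]
So Lemma~\ref{lem:cost} applies to every $W_j$, with $Q=Q_{j-1}$ and with the same $t^*$. Writing $h(L,Q):=\frac1LH(w_L(t^*)\mid X^*_Q)$, we get
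\begin{equation}
\label{eq:sum}
\sum_{j=1}^m\frac{\Sigma(W_j)}{2A}\le513\sum_{j=1}^m\bigl(h(L_j,Q_{j-1})-h(L_j,Q_j)\bigr)+128\sum_{j=1}^m\sum_{p\in W_j}\frac{q_p}{L_j}.
\end{equation}

Thanks to the final move, the laws of $t^*$ and $t^*+i$ are within $P^{-9}$ in total variation for $0\le i\le P$. Hence $q_p/L_j\le\Prob(X^*\in B_p)+P^{-9}$ for $p\in W_j$. The double sum in \eqref{eq:sum} is therefore at most $\E N_P(X^*)+1$.

Now let $L'\le P$ be a multiple of $L$, and cut $w_{L'}(t^*)$ into words of length $L$. The residues at the start of each of these words are determined by $X^*_Q$ and the preceding words. Thus
\[
H\bigl(w_{L'}(t^*)\mid X^*_Q\bigr)\le\sum_{0\le i<L'/L}H\bigl(w_L(t^*+iL)\mid\gamma(t^*+iL)_Q\bigr).
\]
By (E2) and $D\le P$, we deduce that $h(L',Q)\le h(L,Q)+1/P$. Since $L_j$ divides $L_{j+1}$, the first sum on the right-hand side of \eqref{eq:sum} is at most
\[
h(L_1,\varnothing)+m/P\le d\log(2D+1)+1.
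\]
In view of \eqref{eq:windows}, we obtain $\E N_P(X^*)\ge c\,\Sigma-C\log D$. Some value of $t^*$ therefore satisfies the desired inequality.
\end{proof}

\section{Residues can be made almost uniform}
\label{sec:uniform}

Fix a window $W$ at scale $T$. This section provides a jump after which the residue modulo a random prime is almost uniform, even for an observer who holds a fair amount of side information.

\begin{prop}
\label{prop:uniform}
Let $k$ be an integer with $T^{2\eps}\le k\le T^{1-4\eps}$. There is a jump of range $\exp(kT^\eps)$ with the following property. Apply it to any time, and let $X$ be the point of the path thus reached. Then, for every random variable $Z$ defined jointly with $X$ and independent of the random prime $p$,
\[
\Av\,\delta(X_p\mid Z)\le\frac{H(Z)}{k}+o(1).
\]
\end{prop}

\subsection{Sums of points of a path contain a long progression}

\begin{lemm}
\label{lem:geometry}
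Let $s\in\N$, let $R\ge1$ be an integer, and set
\[
F:=\{\gamma(s+i)-\gamma(s)\,:\,0\le i\le(2R)^d\}.
\]
There are a vector $u\in\Z^d$ with $0<\|u\|\le D(2R)^d$ and a set $\mathcal E\subset\Z^d$ of size $\mathcal O(D^d)$ such that each of $u,2u,\dots,Ru$ is the sum of $d$ elements of $F$ and one element of $\mathcal E$.
\end{lemm}

\begin{proof}
Let $F^+$ be the union of $F$ and the canonical basis of $\Z^d$. Choose $v_1,\dots,v_d\in F^+$ maximising $|\det(v_1,\dots,v_d)|$, which is then nonzero. Let $\Lambda$ be the lattice they generate, and let $\Pi:=\{\sum_i\theta_iv_i:\theta\in[-1,1]^d\}$. By Cramer's rule, $F^+\subset\Pi$.

Cut $\Pi$ into $(2R)^d$ translates of $\frac1{2R}\Pi$. As $F$ has $(2R)^d+1$ elements, two of them lie in the same piece. Let $u$ be their difference. Then $u,2u,\dots,Ru$ all belong to $\Pi$.

For each $i$, let $c_i:[0,1]\to\Pi$ be a polygonal curve from 0 to $v_i$. We take it to follow the translated path if $v_i\in F$, and to be straight otherwise. Every point of $c_i$ is within distance $D$ of $F$. The formula $\theta\mapsto\sum_ic_i(\theta_i)$ defines a continuous map $\R^d/\Z^d\to\R^d/\Lambda$. Straightening the curves shows that it is homotopic to the homeomorphism $\theta\mapsto\sum_i\theta_iv_i$. It has degree $\pm1$, hence is onto.

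Every $z\in\Pi\cap\Z^d$ can therefore be written as $\sum_ic_i(\theta_i)+z'$ with $z'\in\Lambda\cap(d+1)\Pi$. This last set has $(2d+3)^d$ elements. Replacing each $c_i(\theta_i)$ by a nearest point of $F$ creates an error which is an integer vector of norm at most $dD$. We let $\mathcal E$ consist of all sums of such a $z'$ and such an error.
\end{proof}

\subsection{From dependent sums to independent sums}
The $d$ points provided by Lemma~\ref{lem:geometry} depend on one another in a way that we do not control. The next lemma removes this dependence, at the price of using more summands.

\begin{lemm}
\label{lem:coupled}
Let $U^1,\dots,U^d$ be random elements of a finite abelian group $G$, with an arbitrary joint law. Let $\mu$ be the average of their $d$ laws, and let $m\ge1$. A sum of $2d^2m$ independent variables of law $\mu$ has deficit at most
\[
\frac{d\log|G|}{m^2}+2\,\delta(U^1+\dots+U^d).
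\]
\end{lemm}

\begin{proof}
Let $f(n)$ be the deficit of a sum of $n$ independent variables of law $\mu$, so that $f(0)=\log|G|$. By (E3), the nonnegative sequence $g(n):=f(n)-f(n+1)$ is nonincreasing. Set $S:=U^1+\dots+U^d$. We first show that, for every $n\ge1$,
\begin{equation}
\label{eq:improve}
f(dn)\le d\,g(n)+\delta(S).
\end{equation}
Let $V^1,\dots,V^d$ be independent variables of law $\mu^{*n}$, independent of $\mathbf U:=(U^1,\dots,U^d)$, and let $V$ be their sum. As $V+S$ is a function of the $V^i+U^i$, we have
\begin{align*}
H(V+S)-H(V)=I(V+S;\mathbf U)&\le I\bigl((V^i+U^i)_{i\le d};\mathbf U\bigr)\\
&\le\sum_{i=1}^d\bigl(H(V^i+U^i)-H(V^i)\bigr).
\end{align*}
By concavity of entropy, the last sum is at most $d\,g(n)$. Since $H(V+S)\ge H(S)$, inequality \eqref{eq:improve} follows.

Monotonicity of $g$ gives $g(m)\le f(0)/m$ and $g(2dm)\le f(dm)/(dm)$. Applying \eqref{eq:improve} with $n=m$ and with $n=2dm$, we get
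\[
f(dm)\le\frac{d\,f(0)}{m}+\delta(S)\qquad\text{and}\qquad f(2d^2m)\le\frac{f(dm)}{m}+\delta(S).
\]
These two inequalities imply the lemma.
\end{proof}

\subsection{One jump reduces the deficit}
Set
\[
\lambda:=\lceil\log T\rceil,\qquad m:=\lceil\lambda^{2/3}\rceil,\qquad M:=2d^2m.
\]
Note that $\log D\le\lambda$ and that $\log p\le2\lambda$ for all $p\in W$. Let $p_0,p_1,p_2,\dots$ be independent random primes and let $J_i:=(p_1,\dots,p_i)$. For a random element $X$ of $\Z^d$, define
\[
\Delta_k(X):=\Av\,\delta(X_{p_0}\mid X_{J_k}).
\]
This quantity is nondecreasing in $k$ and at most $2\lambda$. By exchangeability and the chain rule, for every $Z$ independent of the primes and every $k$,
\begin{equation}
\label{eq:pinning}
\sum_{i=0}^k\Av\,I(X_{p_0};Z\mid X_{J_i})=\Av\,I(X_{J_{k+1}};Z)\le H(Z).
\end{equation}

\begin{lemm}
\label{lem:step}
Let $k\ge T^{2\eps}$ be an integer such that $k^+:=k\lambda^{15}$ is at most $T^{1-3\eps}$. There is a jump of range $\exp(k^+)$ such that, if $t'$ is obtained by applying it to any random time $t$, then
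\[
\Delta_k(\gamma(t'))\le\Bigl(1-\frac1M\Bigr)\Delta_{k^+}(\gamma(t))+\mathcal O\Bigl(\frac{\lambda^{-1/3}}{M}\Bigr).
\]
\end{lemm}

\begin{proof}
Set $n:=k\lambda^3$ and $R:=\lceil e^{2n\lambda}\rceil$. For each time $s$, apply Lemma~\ref{lem:geometry}. Taking $\tau$ uniform in $\{1,\dots,R\}$, we can write
\[
\tau u=U^1+\dots+U^d+e,
\]
where $U^i\in F$ and $e\in\mathcal E$ are functions of $\tau$. Let $\mu_s$ be the average of the laws of the $U^i$. Our jump sends $s$ to a time $s'$ such that $\gamma(s')-\gamma(s)$ has law $\mu_s$. Its range is $(2R)^d=\exp(\mathcal O(k\lambda^4))$.

\smallskip
\emph{Step 1: sums of $M$ displacements are almost uniform.} Fix $s$. Let $V^1,\dots,V^M$ be independent of law $\mu_s$, and let $V$ be their sum. We claim that, for every $Z$ with $H(Z)\le2Mk\lambda$,
\begin{equation}
\label{eq:flat}
\Av\,\delta(V_p\mid Z)=\mathcal O(\lambda^{-1/3}).
\end{equation}

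Let $J$ be a tuple of $n$ fresh independent random primes. Let $G$ be the product of the $n$ corresponding fields, so that $\log|G|\le2n\lambda\le\log R$. The order of $u_J$ in $G$ is the product of the distinct primes $p$ of $J$ such that $u_p\neq0$. This order is at most $R$, so each value of $\tau u_J$ has probability at most twice its inverse. Therefore $\delta(\tau u_J)\le\log2+2\lambda N$, where $N$ counts the entries $p$ of $J$ that repeat an earlier entry or satisfy $u_p=0$.

Since $\log(2\|u\|)=\mathcal O(n\lambda)$, inequality \eqref{eq:kernel} shows that each entry is counted in $N$ with probability $\mathcal O(nT^{-1+\eps})=\mathcal O(T^{-2\eps})$. As $H(e)=\mathcal O(\lambda)$ and $n\ge T^{2\eps}$, we get
\[
\Av\,\delta\bigl((U^1+\dots+U^d)_J\bigr)\le\Av\,\delta(\tau u_J)+H(e)=\mathcal O(n\lambda T^{-2\eps}).
\]
Lemma~\ref{lem:coupled} now gives $\Av\,\delta(V_J)=\mathcal O(n\lambda/m^2+n\lambda T^{-2\eps})=\mathcal O(n\lambda^{-1/3})$. Finally,
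\[
n\,\Av\,\delta(V_p\mid Z)\le\Av\,\delta(V_J\mid Z)\le\Av\,\delta(V_J)+H(Z),
\]
and $2Mk\lambda/n=\mathcal O(\lambda^{-4/3})$. This proves \eqref{eq:flat}.

\smallskip
\emph{Step 2: the displacement is almost independent of one residue.} Let $X:=\gamma(t)$ and $U:=\gamma(t')-X$. By (E5), we have $H(U)=\mathcal O(k\lambda^4)$. By \eqref{eq:pinning}, there is an integer $i\in[k,k^+]$ such that
\[
\Av\,I(X_{p_0};U\mid X_{J_i})\le2H(U)/k^+=\mathcal O(\lambda^{-11}).
\]
With the primes fixed, draw $\widetilde X\in\F_{p_0}$ from the conditional law of $X_{p_0}$ given $X_{J_i}$, independently of $(t,U)$ conditionally on $X_{J_i}$. By (E1), (E2) and Jensen's inequality, replacing $X_{p_0}$ by $\widetilde X$ changes the average of $\delta(X_{p_0}+U_{p_0}\mid X_{J_i},U_{J_k})$ by $\mathcal O(\lambda^{-11/4})$. Now $\gamma(t')_{J_k}$ is a function of $(X_{J_i},U_{J_k})$, and $X_{J_i}$ is a function of $t$. Hence
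\begin{align}
\Delta_k(\gamma(t'))&\le\Av\,\delta(X_{p_0}+U_{p_0}\mid X_{J_i},U_{J_k})\notag\\
&\le\Av\,\delta(\widetilde X+U_{p_0}\mid t,U_{J_k})+\mathcal O(\lambda^{-11/4}).\label{eq:decouple}
\end{align}

\smallskip
\emph{Step 3: one displacement does its share of the work of $M$.} Fix the primes and condition on $t=s$. Then $\widetilde X$ and $U$ are independent, and $U$ has law $\mu_s$. Take $V^1,\dots,V^M$ as in Step~1, independent of $\widetilde X$, and let $Z:=(V^1_{J_k},\dots,V^M_{J_k})$. Given $Z$, the variables $\widetilde X,V^1_{p_0},\dots,V^M_{p_0}$ are independent. Applying (E3) repeatedly under this conditioning, we obtain
\[
H(\widetilde X+V_{p_0}\mid Z)-H(\widetilde X)\le M\bigl(H(\widetilde X+U_{p_0}\mid U_{J_k})-H(\widetilde X)\bigr).
\]
The first term is at least $H(V_{p_0}\mid Z)$. In terms of deficits, this reads
\[
\delta(\widetilde X+U_{p_0}\mid U_{J_k})\le\Bigl(1-\frac1M\Bigr)\delta(\widetilde X)+\frac1M\,\delta(V_{p_0}\mid Z).
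\]
The variable $Z$ does not depend on $p_0$ and has entropy at most $2Mk\lambda$. By \eqref{eq:flat}, the average of $\delta(V_{p_0}\mid Z)$ over $p_0$ is $\mathcal O(\lambda^{-1/3})$, whatever $s$ and $J_k$. The average of $\delta(\widetilde X)$ over $s$ and the primes is $\Delta_i(X)$, which is at most $\Delta_{k^+}(X)$. We conclude by inserting these bounds in \eqref{eq:decouple} and noting that $\lambda^{-11/4}=\mathcal O(\lambda^{-1/3}/M)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:uniform}]
Let $b:=\lceil2M\log\lambda\rceil$. The reason for taking $M$ much smaller than $\lambda$ is that
\[
\lambda^{15b}=\exp\bigl(\mathcal O(\lambda^{2/3}\log^2\lambda)\bigr)=T^{o(1)}.
\]
We may thus apply successively the jumps of Lemma~\ref{lem:step} with parameters $k\lambda^{15(b-1)},\dots,k\lambda^{15},k$. Their total range is at most $\exp(kT^\eps)$. The point $X$ that they reach satisfies
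\[
\Delta_k(X)\le2\lambda\Bigl(1-\frac1M\Bigr)^b+\mathcal O(\lambda^{-1/3})=\mathcal O(\lambda^{-1/3}).
\]
Given $Z$, use \eqref{eq:pinning} to find $i\le k$ such that $\Av\,I(X_{p_0};Z\mid X_{J_i})\le H(Z)/k$. Then
\[
\Av\,\delta(X_{p_0}\mid Z)\le\Av\,\delta(X_{p_0}\mid X_{J_i},Z)\le\Delta_i(X)+\frac{H(Z)}k\le\Delta_k(X)+\frac{H(Z)}k,
\]
as desired.
\end{proof}

\section{Almost every residue is hit with good probability}
\label{sec:hitting}

We now prove Claim~\ref{claim:hit}. The jump $\jump$ consists of two jumps given by Proposition~\ref{prop:uniform}. The first one, called \defini{far}, has parameter $k_1:=\lfloor T^{1-6\eps}\rfloor$. The second one, called \defini{near}, has parameter $k_2:=\lceil T^{2\eps}\rceil$. Their total range is at most $\exp(T^{1-4\eps})$.

Fix $t$ and $\jump'$. Let $s$ be the time reached from $t$ by the far jump, and let $X:=\gamma(s)$. We shall see that a small sample of the path near $X$ distinguishes $X_p$ from a uniform residue whenever $p$ is bad. By Proposition~\ref{prop:uniform}, this can happen only for few primes.

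\subsection{A small sample and a score}
Set $n:=\lceil T^{4\eps}\rceil$ and $\sigma:=T^{-10\eps}$. Given $s$, draw independent times $t^*_1,\dots,t^*_n$, each obtained from $s$ by the near jump followed by $\jump'$. Each of them has the same law as $t^*$. For $1\le j\le n$ and $0\le i<L$, set
\[
U^{j,i}:=\gamma(t^*_j+i)-X.
\]
Independently of everything else, \defini{keep} each pair $(j,i)$ with probability $\sigma$. Let $Z$ record the kept pairs and the corresponding vectors $U^{j,i}$.

By (E5), each $U^{j,0}$ has entropy $\mathcal O(T^{3\eps})$. Recording whether $(j,i)$ is kept and, if so, the value of $U^{j,i}-U^{j,0}$ costs entropy $\mathcal O(\sigma\log T)$. Hence
\[
H(Z)=\mathcal O(nT^{3\eps}+nL\sigma\log T)=\mathcal O(T^{1-8\eps}\log T)=o(k_1).
\]
Proposition~\ref{prop:uniform} thus yields
\begin{equation}
\label{eq:fair}
\Av\,\delta(X_p\mid Z)=o(1).
\end{equation}

For each $p\in W$, fix a set $E_p\subset\F_p$ of size $\lceil T^{20\eps}\rceil$. If $p$ is bad for $t$, choose it so that $\rho_{t,p}(e)<L/(32p)$ for all $e\in E_p$. Set
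\[
m_p:=\frac{\sigma nL|E_p|}{p}\qquad\text{and}\qquad\kappa:=\frac4\sigma.
\]
As $nL/p\ge T^\eps/2$, we have $m_p\ge\frac12T^\eps\sigma|E_p|\ge\frac12T^{11\eps}$. In particular,
\begin{equation}
\label{eq:sizes}
\kappa=o(m_p)\qquad\text{and}\qquad1+\sigma|E_p|=o(m_p).
\end{equation}

For $a\in\F_p$, $j\le n$ and $e\in E_p$, let $N_{j,e}(a)$ be the number of $i$ such that $(j,i)$ is kept and $a+U^{j,i}_p=e$. The \defini{score} of $a$ is
\[
\Psi_p(a):=\sum_{j=1}^n\sum_{e\in E_p}\psi\bigl(N_{j,e}(a)\bigr),\qquad\text{where}\quad
\psi(N):=\begin{cases}0&\text{if }N=0,\\1&\text{if }N=1,\\-\kappa&\text{if }N\ge2.\end{cases}
\]
It is determined by $(p,a,Z)$. The penalty $-\kappa$ is there because a residue may be hit with small probability and still receive many visits on average. The sample detects only a proportion about $\sigma$ of the repeated visits, so each detected repetition must count for about $1/\sigma$.

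\subsection{The true residue has a low score when the prime is bad}

\begin{lemm}
\label{lem:low}
If $p$ is bad for $t$, then $\Prob\bigl(\Psi_p(X_p)\le m_p/4\bigr)\ge1/2$.
\end{lemm}

\begin{proof}
Let $r_{j,e}$ be the number of $0\le i<L$ such that $\gamma(t^*_j+i)_p=e$. Given $s$ and the times $t^*_j$, the variables $N_{j,e}(X_p)$ are independent and binomial, with parameters $r_{j,e}$ and $\sigma$. Write $\Psi_p(X_p)=\Psi'+\Psi''$, where $\Psi'$ gathers the terms with $r_{j,e}=1$ and $\Psi''$ those with $r_{j,e}\ge2$.

The variable $\Psi'$ is nonnegative, and
\[
\E\Psi'\le\sigma n\sum_{e\in E_p}\rho_{t,p}(e)\le m_p/32.
\]
Hence $\Prob(\Psi'>m_p/8)\le1/4$.

To bound $\Psi''$, condition on $s$ and the $t^*_j$. If $N$ is binomial with parameters $r\ge2$ and $\sigma$, then
\[
\Prob(N\ge2)\ge\binom r2\sigma^2(1-\sigma)^{r-2}\ge\frac\sigma2\,\Prob(N=1).
\]
Consequently, $\E\psi(N)\le-\frac\kappa2\Prob(N\ge2)$ and $\E\psi(N)^2\le2\kappa^2\,\Prob(N\ge2)$. Let $v$ be the sum of the probabilities $\Prob(N\ge2)$ over all terms of $\Psi''$. Then $\Psi''$ has mean at most $-\kappa v/2$ and variance at most $2\kappa^2v$. By Chebyshev's inequality, for every $y>0$,
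\[
\Prob(\Psi''>y)\le\frac{2\kappa^2v}{(y+\kappa v/2)^2}\le\frac\kappa y.
\]
For $y=m_p/8$, this is at most $1/4$ by \eqref{eq:sizes}.
\end{proof}

\subsection{A uniform residue has a high score}
In the rest of this section, $p$ is a random prime and, given $p$, the residue $a$ is uniform in $\F_p$ and independent of everything else. The symbols $\Prob$ and $\E$ now integrate over $p$ and $a$ as well.

\begin{lemm}
\label{lem:high}
We have $\Prob\bigl(\Psi_p(a)\le m_p/4\bigr)=o(1)$.
\end{lemm}

\begin{proof}
A \defini{collision} is a triple $(j,i',i)$ such that $i'<i$ and $U^{j,i'}_p=U^{j,i}_p$. Call $(j,i)$ \defini{fresh} if there is no collision of the form $(j,i',i)$. Let $C_p$ be the number of collisions with $j=1$. Since the path is injective and $2DL\le T^3$, inequality \eqref{eq:kernel} gives
\begin{equation}
\label{eq:collisions}
\E C_p\le3AL^2T^{-1+\eps}=o(L).
\end{equation}

Let $\Phi$ be the number of kept fresh pairs $(j,i)$ such that $a+U^{j,i}_p\in E_p$. Let $\Xi$ be the number of collisions $(j,i',i)$ such that $(j,i')$ and $(j,i)$ are both kept and $a+U^{j,i}_p\in E_p$. Each $(j,e)$ contributes at most $\min(1,N_{j,e}(a))$ to $\Phi$, and it contributes at least 1 to $\Xi$ if $N_{j,e}(a)\ge2$. Therefore
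\[
\Psi_p(a)\ge\Phi-(\kappa+1)\,\Xi.
\]
We have $\E[\Xi\mid p]=\sigma^2n\frac{|E_p|}{p}\E[C_p\mid p]$. By \eqref{eq:collisions},
\[
\E\Bigl[\frac{(\kappa+1)\,\Xi}{m_p}\Bigr]=(\kappa+1)\,\sigma\,\frac{\E C_p}{L}=o(1).
\]
It is now enough to prove that $\E|\Phi/m_p-1|=o(1)$.

Let $\iota$ be an independent uniform element of $\{0,\dots,L-1\}$. Given $(s,p)$, let $\nu$ be the law of $U^{1,\iota}_p$, and let $\nu^\circ$ be the part of $\nu$ coming from the event that $(1,\iota)$ is fresh. Given $s$, the point $\gamma(t^*_1+\iota)$ differs from the outcome of the near jump by a vector of entropy $\mathcal O(T^\eps)=o(k_2)$, by (E5). Apply Proposition~\ref{prop:uniform} to the near jump, with this vector as side information. It shows that the deficit of $\nu$ is $o(1)$ on average over $p$, uniformly in $s$. Writing $\pi$ for the uniform law on $\F_p$, we deduce from (E1) and \eqref{eq:collisions} that
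\[
\E\|\nu^\circ-\pi\|_1\le\E\|\nu-\pi\|_1+\frac{\E C_p}{L}=o(1).
\]
Set $\overline\Phi:=\E[\Phi\mid s,p,a]=\sigma nL\,\nu^\circ(E_p-a)$. Since
\[
\frac1p\sum_{a\in\F_p}\Bigl|\nu^\circ(E_p-a)-\frac{|E_p|}p\Bigr|\le\frac{|E_p|}{p}\,\|\nu^\circ-\pi\|_1,
\]
we get $\E|\overline\Phi/m_p-1|=o(1)$.

Given $(s,p,a)$, the variable $\Phi$ is a sum of $n$ independent terms, one for each $j$. Each term is binomial with parameters $r$ and $\sigma$, where $r$ is random. Moreover $r\le|E_p|$, because fresh pairs with the same $j$ give distinct residues. The conditional variance of $\Phi$ is thus at most $(1+\sigma|E_p|)\overline\Phi$. By \eqref{eq:sizes}, we obtain
\[
\E\bigl[(\Phi-\overline\Phi)^2/m_p^2\bigr]=o(1)\cdot\E\bigl[\overline\Phi/m_p\bigr]=o(1),
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Claim~\ref{claim:hit}]
By \eqref{eq:fair} and (E1), the laws of $(p,X_p,Z)$ and $(p,a,Z)$ are within $o(1)$ in total variation. Lemmas~\ref{lem:low} and \ref{lem:high} then give
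\[
\tfrac12\,\Prob(p\text{ is bad for }t)\le\Prob\bigl(\Psi_p(X_p)\le m_p/4\bigr)\le\Prob\bigl(\Psi_p(a)\le m_p/4\bigr)+o(1)=o(1).
\]
This proves the claim, hence Theorem~\ref{thm:sieve}.
\end{proof}

\section{Application to number fields and binary forms}
\label{sec:applications}

In this section, constants may depend on the number field and its basis, or on the binary form.

\subsection{Number fields}
Let $\PP$ be the set of primes $p$ that are the norm of a prime ideal of $\OK$. For each of them, choose such an ideal and let $\phi_p$ be the reduction modulo this ideal. If $v\neq0$ and $\phi_p(v)=0$, then $p$ divides the nonzero integer $\mathrm N_{K/\Q}(v)$. The norm being a homogeneous polynomial of degree $d$ in the coordinates, \eqref{eq:H} holds for some $A$.

Mertens' theorem for number fields \cite{rosen} states that the sum of $1/\mathrm N\mathfrak p$ over the prime ideals of norm at most $y$ is $\log\log y+\mathcal O(1)$. The ideals of non-prime norm contribute $\mathcal O(1)$, and at most $d$ prime ideals lie above each $p$. Hence, for $P\ge16$,
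\begin{equation}
\label{eq:mertens}
\sum_{\substack{p\in\PP\\ \log P<p\le P}}\frac1p\ \ge\ \frac1d\log\log P-\log\log\log P-\mathcal O(1)\ \ge\ \frac1{2d}\log\log P-\mathcal O(1).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:omega}]
Increasing $C$ takes care of bounded values of $n$, so assume that $n$ is large. Apply Theorem~\ref{thm:sieve} with $\beta_p=0$ and $P=\lfloor\sqrt{\log n}\rfloor$. We conclude by \eqref{eq:mertens}, since $\omega(x)\ge N_P(x)$ and $\log\log P=\log\log\log n-\mathcal O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:moat}]
Let $h$ be the class number of $K$. Any product of more than $h$ nonzero prime ideals has a proper nonempty subproduct that is principal, because two of its partial products lie in the same class. An irreducible element $x$ therefore satisfies $\omega(x)\le h$. By Theorem~\ref{thm:omega}, a $D$-connected set of at least $n\ge16$ irreducible elements can exist only if $c\log\log\log n\le h+C\log D$. As $D\ge2$, this gives $\log\log\log n=\mathcal O(\log D)$.
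\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periodic}]
For $p\in\PP$, let $B_p$ be the chosen coset of the kernel of $\phi_p$ if there is one, and any coset otherwise. Take $P=\lfloor\exp(D^C)\rfloor$. By \eqref{eq:mertens}, the right-hand side of \eqref{eq:main} is positive for all $D\ge2$, provided the constant $C$ in the definition of $P$ is large enough. Every $D$-connected set with at least $\exp(P^2)$ elements then contains a black point, and $P^2\le\exp(2D^C)$.
\end{proof}

\subsection{Binary forms}

\begin{proof}[Proof of Theorem~\ref{thm:forms}]
Let $\PP$ be the set of primes $p$ such that $F(X,1)$ has a root $a_p$ modulo $p$. Set $\phi_p(x,y):=x-a_py$ and $\beta_p:=0$. If $\phi_p(v)=0$, then $p$ divides $F(v)$. As $F$ vanishes at no nonzero integer point, \eqref{eq:H} holds for some $A$.

Let $K$ be the field generated by a root of $F(X,1)$. With finitely many exceptions, $\PP$ consists of the primes that are norms of prime ideals of $\OK$. So \eqref{eq:mertens} holds, with the degree of $F$ in place of $d$. We conclude as in the proof of Theorem~\ref{thm:omega}.
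\end{proof}

\end{document}
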